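\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rr}{{\mathbb{R}}}
\newcommand{\Cc}{{\mathbb{C}}}
\newcommand{\Zz}{{\mathbb{Z}}}
\newcommand{\Tt}{{\mathbb{T}}}
\newcommand{\Hh}{{\overline{H}}}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cqd}{\hfill $\blacksquare$\medskip}
\newcommand{\Pf}{{\noindent \sc Proof. \ }}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}
\title[Beyond the principal eigenvalue]{Stochastic Aubry-Mather theory beyond the principal eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The viscous effective Hamiltonian is a principal eigenvalue, and its
vanishing viscosity limit is Mather's function. We find the limit of the
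rest of the spectrum for a particle on the circle in an arbitrary time
periodic potential. The higher eigenvalues are the values of the effective
Hamiltonian at complex momenta. We prove that this function converges on the
whole complex plane, and we identify the limit through a Mather problem with
a pressure term. This gives a Weyl law for a non-selfadjoint problem, with no
assumption of integrability, analyticity or smallness. The associated measures
always converge. Finally we obtain a Poisson representation of Mather's
function and a trace formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends stochastic Aubry-Mather theory from the principal
eigenvalue to the whole spectrum, for one and a half degrees of freedom.
Let $V(x,t)$ be a real H\"older continuous function on $\Tt^2=\Rr^2/\Zz^2$,
let $\sigma>0$ be the diffusion rate, and put $\ep=\sigma^2$. For real $P$
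there is exactly one constant $\Hh_\ep(P)$ for which the cell problem
\begin{equation}\label{cell}
u_t-\frac\ep2u_{xx}+\frac12(P+u_x)^2+V=\Hh_\ep(P)
\end{equation}
has a periodic solution. The substitution $\psi=e^{-(Px+u-\Hh_\ep t)/\ep}$
turns (\ref{cell}) into
\begin{equation}\label{heat}
\ep\psi_t=\frac{\ep^2}2\psi_{xx}+V\psi,
\end{equation}
with $\psi(x+1,t)=e^{-P/\ep}\psi(x,t)$. The nonzero eigenvalues of the time
one map of this problem are its Floquet multipliers
$\Lambda_1(P),\Lambda_2(P),\dots$. We list them with algebraic multiplicity,
by decreasing modulus. For real $c$ it is known \cite{JKM}, \cite{Gomes},
\cite{Bessi} that
\begin{equation}\label{real}
\Hh_\ep(c)=\ep\log\Lambda_1(c)\longrightarrow\alpha(c)\qquad(\ep\to0)
\end{equation}
locally uniformly, where $\alpha$ is Mather's function \cite{Mather}. (Both
sides are $1$-Lipschitz in $V$ for the uniform norm, so the smooth case
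implies the H\"older case.)

The other multipliers are the relaxation rates of the optimal diffusion and of
the forced Burgers equation. If $V=V(x)$ and $c=0$ they obey Weyl's law. In
general the problem is not selfadjoint, and the classical flow has no action
variables to quantize. We show that the multipliers nevertheless have a
classical limit. For $\eta>0$ let
\begin{equation}\label{primal}
G(c,\eta)=\max\int_{\Tt^2}\Big(cq-\frac{q^2}{2\theta}+V\theta
-\frac{\theta^3}6\Big)dx\,dt,
\end{equation}
where $\theta\ge0$, $\theta_t+q_x=0$ and $\int\theta=\eta$. Without its last
term, (\ref{primal}) is Mather's problem. Put
\begin{equation}\label{defH}
\Hh(c+i\eta)=G_\eta(c,\eta)+iG_c(c,\eta),\qquad \Hh(c)=\alpha(c),
\end{equation}
and extend $\Hh$ to $\eta<0$ by conjugation. The cell problem (\ref{cell}) is
uniquely solvable for every complex $P$ with $\Im P\notin\pi\ep\Zz$. Our main
result, theorem \ref{main}, is that for every $V$
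$$
\Hh_\ep\longrightarrow\Hh\qquad\text{locally uniformly on }\Cc .
$$
In particular we obtain the Weyl law
$$
\ep\log|\Lambda_j(c)|\longrightarrow\Re\Hh(c+i\eta)
\qquad\text{whenever }\pi\ep j\to\eta,
$$
of which (\ref{real}) is the case $j=1$. The imaginary part of $\Hh$ gives the
speed of the nodal lines. The measure attached to the first $N$ multipliers
converges to the unique maximizer of (\ref{primal}) when $\pi\ep N\to\eta>0$.
So the selection problem, which is the main difficulty for $N=1$, disappears.

The paper is arranged as follows. In section \ref{sec2} we study
(\ref{primal}) and its dual. In section \ref{sec3} we solve the complex cell
problem, and in section \ref{sec4} we relate it to non-colliding particles.
Section \ref{sec5} compares sums of Floquet exponents with the primal and dual
problems. We then prove the convergence theorems (section \ref{sec6}) and the
trace formula (section \ref{sec7}), and give examples (section \ref{sec8}).

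The relaxed Mather problem \cite{Mane}, its stochastic version, and the use of
duality and of the logarithmic transform in that setting come from the work
leading to \cite{Gomes}. Later work on the vanishing viscosity limit concerns
the principal eigenfunction. Convergence or selection criteria are given in
\cite{Bessi}, \cite{Anan}, \cite{AIPS}, and Liu, Tran and Yu \cite{LTY} showed
that convergence can fail. The Bohr-Sommerfeld rules and Weyl laws of
\cite{MS}, \cite{HS} for non-selfadjoint operators need analytic coefficients
and a perturbative or integrable setting. A complex extension of Mather's
$\beta$ function is constructed in \cite{CMSS} for twist maps close to
integrable ones.

Several of our tools are borrowed. For fixed $\ep$, the structure described in
sections \ref{sec3} and \ref{sec4} is essentially Krichever's \cite{Kri}; see
also \cite{AF}. We include a short proof in the form we need. The functional
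in (\ref{primal}) is Matytsin's action \cite{Mat} with a potential added. That
action governs the large deviations of non-intersecting Brownian bridges
\cite{GZ}. Problem (\ref{primal}) is also a first order mean field game
\cite{CG}, and a relative of Evans' regularization \cite{Evans}. Our function
$G_\ep$ is modelled on the Ronkin function of dimer theory \cite{KO}. The upper
bound in section \ref{sec5} uses the trace method of \cite{Ruelle},
\cite{Lieb}. The lower bound inserts Harriman's orbitals \cite{Har} in an
inequality of Donsker-Varadhan type \cite{DV}.

Our method requires one space variable and a Hamiltonian that is quadratic in
the momentum. We do not prove that the complex solutions $u$ of (\ref{cell})
themselves converge.

\section{Mather measures with pressure}\label{sec2}

Here we solve (\ref{primal}) by duality and collect the properties of $G$
that are used later. Integrals are over $\Tt^2$ unless stated otherwise, and
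$\langle V\rangle=\int V$.

A probability measure $\mu$ on $\Tt^2\times\Rr$ with finite second moment is
closed if $\int(\phi_t+v\phi_x)d\mu=0$ for all $\phi\in C^1(\Tt^2)$. Then
$$
\alpha(c)=\sup_{\mu\text{ closed}}\int\Big(cv-\frac{v^2}2+V\Big)d\mu .
$$
We call $(\theta,q)\in L^3\times L^{3/2}$ an admissible pair of mass $\eta$ if
$\theta\ge0$, $\int\theta=\eta$, and $\int(\phi_t\theta+\phi_xq)=0$ for all
$\phi\in C^1(\Tt^2)$. Let $J(\theta,q)$ be the integral in (\ref{primal}).
Where $\theta=0$ we read $q^2/\theta$ as $0$ if $q=0$ and as $+\infty$
otherwise. Thus $J$ is concave, and $G$ is its supremum. Write
$$
A_\phi=\phi_t+\frac12(c+\phi_x)^2+V,\qquad
F(a)=\sup_{\theta\ge0}\Big(a\theta-\frac{\theta^3}6\Big)=\frac13(2a_+)^{3/2}.
$$

\begin{teo}\label{dual}
Problem (\ref{primal}) has a unique maximizer, and
\begin{equation}\label{dualeq}
G(c,\eta)=\inf_{\phi\in C^1(\Tt^2),\ \lambda\in\Rr}
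\Big\{\lambda\eta+\int F(A_\phi-\lambda)\Big\}.
\end{equation}
\end{teo}
\Pf On $L^{3/2}\times L^3$ the function
$$
h_1(a,b)=\int F\Big(a+\frac12(c+b)^2+V\Big)
$$
is convex and bounded on bounded sets, hence continuous. Let
$h_2(a,b)=\lambda\eta$ if $(a,b)=(\phi_t-\lambda,\phi_x)$ for some $\phi$ and
$\lambda$, and $h_2=+\infty$ otherwise. The right side of (\ref{dualeq}) is
$\inf(h_1+h_2)$. The Fenchel-Rockafellar theorem \cite[Theorem 1.12]{Brezis}
gives
$$
\inf(h_1+h_2)=\max_{(\theta,q)}\big\{-h_1^*(\theta,q)-h_2^*(-\theta,-q)\big\}.
$$
The transform $h_1^*$ is computed pointwise. Taking $a+\frac12(c+b)^2+V$ and
$b$ as independent variables, we find $-h_1^*=J$ if $\theta\geq0$, and
$-h_1^*=-\infty$ otherwise. The transform $h_2^*(-\theta,-q)$ is $0$ if the two
linear constraints hold, and $+\infty$ otherwise. This proves (\ref{dualeq})
and existence. Strict convexity of $\theta^3$ determines $\theta$, and then
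strict convexity of $q^2$ determines $q$. \cqd

Set
$$
G_0(c,\eta)=\frac{c^2\eta}2+\langle V\rangle\eta-\frac{\eta^3}6 .
$$
This is a harmonic function of $(c,\eta)$.

\begin{pro}\label{props}
Let $(\theta,q)$ be the maximizer at $(c,\eta)$.
\begin{enumerate}
\item[(a)] $G$ is the supremum of $J$ over smooth admissible pairs with
positive density.
\item[(b)] $0\le G-G_0\le\eta\osc V$.
\item[(c)] $G$ is convex in $c$, strictly concave in $\eta$, and locally
semiconvex in $(c,\eta)$. Where it is differentiable,
$$
G_c=\int q,\qquad
G_\eta=\frac1\eta\int\Big(cq-\frac{q^2}{2\theta}+V\theta-\frac{\theta^3}2\Big).
$$
\item[(d)] $G(c,\eta)/\eta\to\alpha(c)$ as $\eta\to0$, locally uniformly.
\item[(e)] If $G^W$ is the value for the potential $V+W$, then
$$
G^W\le G+\int W\theta+\int F(|W|).
$$
\end{enumerate}
\end{pro}
\Pf (a) Mollify $(\theta,q)$. By Jensen's inequality $\int q^2/\theta$ and
$\int\theta^3$ do not increase. The integral $\int q$ is unchanged and
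$\int V\theta$ changes by $o(1)$. Then take a convex combination with the pair
$(\eta,0)$, giving the latter a small weight.

(b) The constant pair $(\eta,c\eta)$ gives $G\ge G_0$. Also
$cq-q^2/(2\theta)\le c^2\theta/2$ and $\int\theta^3\ge\eta^3$.

(c) $G$ is a supremum of affine functions of $c$. Strict concavity in $\eta$
follows by averaging two maximizers of different masses. The pair
$(\eta'/\eta)(\theta,q)$ gives
$$
G(c',\eta')\ge\frac{\eta'}\eta\int\Big(c'q-\frac{q^2}{2\theta}+V\theta\Big)
-\frac{\eta'^3}{6\eta^3}\int\theta^3,
$$
with equality at $(c',\eta')=(c,\eta)$. The inequalities $J(\theta,q)\ge G_0$
and $(\int q)^2\le\eta\int q^2/\theta$ show that the coefficients of this
polynomial are locally bounded. This gives semiconvexity and the two formulas.

(d) By scaling, $G/\eta$ is the supremum over pairs of mass one of the same
functional, with $\eta^2\theta^3/6$ as its last term. So it increases as $\eta$
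decreases. Each such pair of finite action defines a closed measure, with
$v=q/\theta$, so the limit is at most $\alpha$. Mollifying the projections of
$\mu$ and $v\mu$ to $\Tt^2$, as in (a), gives the opposite inequality. Dini's
theorem gives local uniformity.

(e) Let $J'=J+\frac16\int\theta^3$, which is concave, and let $(\theta',q')$ be
admissible. Optimality along the segment between the two pairs gives
$$
J'(\theta',q')-J'(\theta,q)\le\frac12\int\theta^2(\theta'-\theta).
$$
For $a,b\ge0$ we have $b^3-a^3-3a^2(b-a)=(b-a)^2(b+2a)\ge|b-a|^3$. Hence
$J(\theta',q')\le G-\frac16\int|\theta'-\theta|^3$. Add $\int W\theta'$ and use
the definition of $F$. \cqd

\section{The complex cell problem}\label{sec3}

In this section $\ep$ is fixed and $P=c+i\eta$ is complex. We show that the
solutions of (\ref{cell}) account for all the Floquet multipliers.

A Bloch solution is a nonzero solution of (\ref{heat}) on $\Rr^2$ with
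$$
\psi(x+1,t)=\kappa\psi(x,t),\qquad\psi(x,t+1)=\Lambda\psi(x,t),
\qquad\kappa\Lambda\ne0.
$$
If $\kappa=e^{-P/\ep}$, then $f=e^{Px/\ep}\psi$ is periodic in $x$ and
$\ep f_t=\frac12(\ep\partial_x-P)^2f+Vf$. The time one map $M(P)$ of this
equation is compact on $L^2(\Tt)$, holomorphic in $P$, and norm continuous in
$V$. Its nonzero eigenvalues are the $\Lambda_j(P)$, and their moduli are
continuous in $P$. By the Schauder estimates, if eigenvalues converge to a
nonzero limit, then the normalized Bloch solutions converge along a
subsequence in $C^1_{loc}$.

Call a complex function $\psi$ \emph{regular} if $\Im(\bar\psi\psi_x)$ never
vanishes. Equivalently, for every real $\gamma$ the function
$\Re(e^{i\gamma}\psi)$ has only simple zeros in $x$. A regular Bloch solution
can be written as
$$
\psi=e^{-(Px+u-Et)/\ep},\qquad u\text{ periodic},
$$
for a unique pair $(P,E)$, which we call its momentum and energy. Then $u$
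solves (\ref{cell}) with right side $E$, and $\Im(P+u_x)\neq0$. At each time,
the zeros of $\Re(e^{i\gamma}\psi)$ have density $|\Im P|/(\pi\ep)$ on every
half line.

We use Angenent's form of Sturm's theorem \cite{Ang}. Let $g$ be a real
solution of (\ref{heat}) on a rectangle, with no zeros on its two lateral
sides. Then the number of zeros of $g(\cdot,t)$ is finite after the initial
time and is nonincreasing in $t$. It drops strictly across every time at which
there is a multiple zero.

\begin{lem}\label{hurwitz}
Let $g_k$ be real $C^1$ functions on $\Rr^2$ with only simple zeros in $x$.
Suppose they converge in $C^1_{loc}$ to a solution $g$ of (\ref{heat}), and
that no $g(\cdot,t)$ vanishes identically on a half line. Then $g$ has only
simple zeros.
\end{lem}
\Pf Suppose $(x_0,t_0)$ is a multiple zero. Choose a rectangle around it with
$g\ne0$ on the lateral sides. By Sturm's theorem there are $t_1<t_0<t_2$ at
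which all the zeros in the rectangle are simple, with more zeros at $t_1$ than
at $t_2$. The same then holds for $g_k$ when $k$ is large. But by the implicit
function theorem the number of zeros of $g_k$ in the rectangle does not depend
on $t$. \cqd

\begin{lem}\label{limit}
Fix $P$ with $\Im P\notin\pi\ep\Zz$. Suppose a Bloch solution $\psi$ is a
$C^1_{loc}$ limit of regular Bloch solutions of momentum $P$, possibly for
varying potentials. Then $\psi$ is regular and has momentum $P$.
\end{lem}
\Pf By forward uniqueness and the Bloch condition, no $\psi(\cdot,t)$ is
identically zero. Let $\psi(x,t)\ne0$. Since $\kappa$ is not real,
$\Re(e^{i\gamma}\kappa^m\psi(x,t))$ cannot vanish for two consecutive integers
$m$. So lemma \ref{hurwitz} applies for each $\gamma$. Winding numbers pass to
the limit because $\psi$ has no zeros. \cqd

\begin{lem}\label{separ}
Let $\psi$ and $\tilde\psi$ be regular Bloch solutions of the same equation,
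with $\Re P=\Re\tilde P$ and $|\Im P|\ne|\Im\tilde P|$. Then
$\Re E\ne\Re\tilde E$.
\end{lem}
\Pf Suppose $\Re E=\Re\tilde E$. An integer translation then takes
$\psi+a\tilde\psi$ to a nonzero multiple of $\psi+a'\tilde\psi$, with
$|a'|=|a|$. Let $R$ be the set of $r\geq0$ such that $\psi+a\tilde\psi$ is
regular whenever $|a|=r$. This condition only has to be checked on $[0,1]^2$,
so $R$ is open. It contains $0$.

For $a\neq0$, the zeros of $\Re(e^{i\gamma}\psi)$ and of
$\Re(e^{i\gamma}a\tilde\psi)$ have different densities. So the sum of these two
functions does not vanish on a half line, and $R$ is closed by lemma
\ref{hurwitz}. Hence $R=[0,\infty)$. But $\psi+a\tilde\psi$ has a zero for
$a=-\psi(0,0)/\tilde\psi(0,0)$, a contradiction. \cqd

\begin{teo}\label{complexcell}
Let $P=c+i\eta$ with $\pi(j-1)\ep<|\eta|<\pi j\ep$, $j\geq1$. There is exactly
one complex number $\Hh_\ep(P)$ for which (\ref{cell}) has a classical periodic
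solution. The solution is unique up to a constant, $\Im(P+u_x)$ never
vanishes, and
$$
e^{\Hh_\ep(P)/\ep}=\Lambda_j(P).
$$
The function $\Hh_\ep$ is holomorphic in each of these strips and commutes with
conjugation. Its real part is strictly decreasing in
$\eta\in(0,\infty)\setminus\pi\ep\Zz$.
\end{teo}
\Pf List $P+2\pi i\ep\Zz$ as $P_1,P_2,\dots$ by increasing $|\Im P_l|$. Then
$\pi(l-1)\ep<|\Im P_l|<\pi l\ep$, and $P=P_j$. We deform the potential through
$sV$, $0\le s\le1$. For $s=0$ the Bloch solutions are exponentials, with
momentum $P_l$ and energy $P_l^2/2$. The numbers $e_l=\Re P_l^2/2$ decrease
strictly, and $e_l-e_{l+2}\to\infty$. So there are arbitrarily large $N$ with
$e_N-e_{N+1}>2\|V\|_\infty$. Fix one, and let $a=(e_N+e_{N+1})/2$.

If $e^{E/\ep}$ is a multiplier, there is a nonzero $f$ on $\Tt^2$ with
$$
\ep f_t+Ef-\tfrac12(\ep\partial_x-P)^2f=sVf.
$$
The symbol of the left side has real parts $\Re E-e_l$. Parseval's identity
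therefore excludes $\Re E=a$. It follows that for every $s$ exactly $N$
multipliers have modulus greater than $e^{a/\ep}$.

Let $S$ be the set of $s$ for which these $N$ multipliers have distinct moduli,
and the $l$-th has a regular Bloch solution of momentum $P_l$. Then $0\in S$,
and $S$ is open by perturbation of simple eigenvalues. At a limit point of $S$,
lemma \ref{limit} gives regular Bloch solutions of momenta $P_1,\dots,P_N$. By
lemma \ref{separ} their multipliers have distinct moduli, so they are the $N$
multipliers in question. Hence $S=[0,1]$.

Since $N$ is arbitrarily large, every $\Lambda_l(P)$ is simple and has a
regular Bloch solution of momentum $P_l$. The case $l=j$ solves (\ref{cell}).
Conversely, a solution of (\ref{cell}) gives a Bloch solution without zeros,
and its winding number in $x$ forces $l=j$. This proves uniqueness, and the
symmetry under conjugation follows.

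Perturbation of a simple eigenvalue shows that $\Hh_\ep$ is holomorphic in $P$
and continuous in $(P,s)$. If $0<\eta<\tilde\eta$, then
$\Re\Hh_\ep(c+i\eta)-\Re\Hh_\ep(c+i\tilde\eta)$ is positive for $s=0$. By lemma
\ref{separ} it vanishes for no $s$. \cqd

\section{Non-colliding particles}\label{sec4}

We next examine the lines $\Im P\in\pi\ep\Zz$, on which $\kappa$ is real. The
result is that $\Hh_\ep$ derives from a potential $G_\ep$, just as $\Hh$ derives
from $G$ in (\ref{defH}).

Let $D_N=\Lambda_1\cdots\Lambda_N$ and $D_0=1$. The exterior power
$\wedge^NM(P)$ is conjugate to the time one map of
\begin{equation}\label{nbody}
\ep\Psi_t=\sum_{k=1}^N\Big(\frac{\ep^2}2\partial_k^2+V(x_k,t)\Big)\Psi .
\end{equation}
It acts on antisymmetric functions that are multiplied by $\kappa$ when one
variable increases by $1$. Its nonzero eigenvalues are the products of $N$
multipliers with distinct indices, so $D_N$ is one of largest modulus. The next
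lemma is the positivity principle of Karlin and McGregor \cite{KM}.

\begin{lem}\label{perron}
Suppose $(-1)^{N-1}\kappa>0$. Then $D_N$ is positive and simple, and every
other eigenvalue of $\wedge^NM(P)$ has smaller modulus. The corresponding
solution $\Psi$ can be taken real. It vanishes only where $x_k-x_l\in\Zz$ for
some $k\neq l$.
\end{lem}
\Pf The functions on which the map acts correspond to the functions on the
convex set $C=\{x_1<\dots<x_N<x_1+1\}$ that satisfy
$$
\Psi(x_2,\dots,x_N,x_1+1)=(-1)^{N-1}\kappa\,\Psi(x_1,\dots,x_N).
$$
Solutions of (\ref{nbody}) in this class vanish on $\partial C$. The factor
above is positive, and $\overline C$ is compact modulo the cyclic shift. By the
strong maximum principle, the time one map is a compact operator with a
strictly positive kernel. For such an operator the spectral radius is a simple
eigenvalue with a positive eigenfunction, and all other eigenvalues have
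smaller modulus (Jentzsch's theorem, \cite[Chapter V]{Sch}). \cqd

Write $\Hh_\ep=h_\ep+ik_\ep$, and for $\eta\geq0$ put
$$
G_\ep(c,\eta)=\int_0^\eta h_\ep(c,\eta')\,d\eta'.
$$

\begin{pro}\label{Geps}
The function $\Hh_\ep$ extends continuously to each closed strip. The function
$k_\ep$ is continuous on $\Cc$ and vanishes on $\Rr$, and
$\partial_cG_\ep=k_\ep$. On $\eta>0$ the function $G_\ep$ is convex in $c$,
concave in $\eta$, and
\begin{equation}\label{gaps}
-\Delta G_\ep=\sum_{j\ge1}\gamma_j(c)\,\delta(\eta-\pi j\ep),\qquad
\gamma_j(c)=\ep\log\Big|\frac{\Lambda_j}{\Lambda_{j+1}}(c+i\pi j\ep)\Big|\ge0 .
\end{equation}
\end{pro}
\Pf Consider again the potentials $sV$. Let $(P,s)$ tend to $(P_0,s_0)$ from
within one strip, with $P_0$ on its boundary. By monotonicity of $h_\ep$, the
multiplier $e^{\Hh_\ep/\ep}$ stays away from $0$. Its cluster set is connected
and lies in the nonzero spectrum of a compact operator, so it is a point. Thus
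$\Hh_\ep$ extends to the closed strip, continuously in $(P,s)$.

Let $K(c,s)$ be the jump of $k_\ep$ across $\eta=\pi j\ep$, with $j\ge1$. For
small $\delta>0$ and $P^\pm=c+i(\pi j\ep\pm\delta)$, the point
$\overline{P^-}$ lies in $P^++2\pi i\ep\Zz$. So theorem \ref{complexcell} gives
$$
e^{\Hh_\ep(P^+)/\ep}\;\overline{e^{\Hh_\ep(P^-)/\ep}}
=\Lambda_{j+1}(P^+)\Lambda_j(P^+)=\frac{D_{j+1}(P^+)}{D_{j-1}(P^+)}.
$$
As $\delta\to0$, $\kappa$ tends to a real number with the sign of $(-1)^j$. By
lemma \ref{perron} the last quotient tends to a positive number. Therefore
$K\in2\pi\ep\Zz$. But $K$ is continuous and vanishes for $s=0$, so $K=0$. The
same argument with $D_1$ gives $k_\ep(c,0)=0$.

The form $\Im(\Hh_\ep\,dP)=k_\ep\,dc+h_\ep\,d\eta$ is closed in each strip, by
Cauchy's theorem. It is closed across the lines because $k_\ep$ is continuous.
It vanishes along the real axis, so $G_\ep$ is a primitive of it. Concavity in
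$\eta$ is the monotonicity of $h_\ep$. Convexity in $c$ follows from
$\partial_ck_\ep=-\partial_\eta h_\ep\ge0$ in the strips. Finally $G_\ep$ is
harmonic in the strips, and $h_\ep$ drops by $\gamma_j$ across the $j$-th line.
\cqd

On the lines $\Im P\in\pi\ep\Zz\setminus\{0\}$ we let $\Hh_\ep$ be its limit
from the side of the real axis. On $\Rr$ the extension agrees with
(\ref{real}).

\section{Sums of Floquet exponents}\label{sec5}

The sum of the first $N$ exponents is the principal eigenvalue of a problem
with $N$ particles. We bound it above by the dual problem and below by the
primal problem. In this section $P=c$ is real, $N$ is odd, and
$\Gamma_N=\ep\log D_N(c)$.

\begin{teo}\label{sums}
If $\ep\to0$ and $\pi\ep N\to\eta>0$, then $\pi\ep\,\Gamma_N\to G(c,\eta)$.
\end{teo}
\Pf Let $\Psi$ be as in lemma \ref{perron}, and put
$\Phi=e^{(c\sum x_k-\Gamma_Nt)/\ep}\Psi$. This is a real antisymmetric function
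on $\Tt^N$, periodic in $t$ and nonzero off the diagonals. It satisfies
\begin{equation}\label{Phi}
\ep\Phi_t+\Gamma_N\Phi=
\sum_k\Big(\frac12(\ep\partial_k-c)^2+V(x_k,t)\Big)\Phi .
\end{equation}

\emph{Upper bound.} Fix a smooth $\phi$ and $\lambda\in\Rr$; by density, smooth
$\phi$ suffice in (\ref{dualeq}). The function
$\tilde\Phi=e^{\sum\phi(x_k,t)/\ep}\Phi$ solves (\ref{Phi}) with $c+\phi_x$ in
place of $c$ and $V+\phi_t$ in place of $V$. For real periodic $g$ and $p$ we
have $\int g(\ep\partial_x-p)^2g\,dx=\int(p^2g^2-\ep^2g_x^2)dx$. Hence, with
the norm of $L^2(\Tt^N)$,
$$
\frac\ep2\frac d{dt}\|\tilde\Phi\|^2+\Gamma_N\|\tilde\Phi\|^2
=\sum_k\int_{\Tt^N}\Big(A_\phi(x_k,t)\tilde\Phi^2
-\frac{\ep^2}2(\partial_k\tilde\Phi)^2\Big).
$$
Let $\mu_1(t)\ge\mu_2(t)\ge\cdots$ be the eigenvalues of the selfadjoint
operator $\frac{\ep^2}2\partial_x^2+A_\phi(\cdot,t)$ on $\Tt$. Since
$\tilde\Phi$ is antisymmetric, the right side is at most
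$(\mu_1+\dots+\mu_N)\|\tilde\Phi\|^2$. Divide by $\|\tilde\Phi\|^2$ and
integrate over a period:
$$
\Gamma_N\le N\lambda+\int_0^1\sum_j(\mu_j(t)-\lambda)_+\,dt .
$$
Cut $\Tt$ into $L$ equal intervals, and let $a_l(t)$ be the maximum of
$A_\phi-\lambda$ on the $l$-th one. Neumann bracketing gives
\begin{align*}
\pi\ep\sum_j(\mu_j-\lambda)_+
&\le\pi\ep\sum_{l=1}^L\sum_{n\ge0}\Big(a_l-\frac{(\pi\ep Ln)^2}2\Big)_+\\
&\le\sum_{l=1}^L\Big(\pi\ep\,(a_l)_++\frac{F(a_l)}L\Big),
\end{align*}
because $\int_0^\infty(a-\xi^2/2)_+d\xi=F(a)$. Let $\ep\to0$ and then
$L\to\infty$. We get
$\limsup\pi\ep\Gamma_N\le\lambda\eta+\int F(A_\phi-\lambda)$. By theorem
\ref{dual}, $\limsup\pi\ep\Gamma_N\le G$.

\emph{Lower bound.} Let $(\theta,q)$ be a smooth admissible pair of mass $\eta$
with $\theta>0$, and put $v=q/\theta$. Choose $y$ on $\Rr^2$ with
$y_x=\theta/\eta$ and $y_t=-q/\eta$. Then $y_t+vy_x=0$ and
$y(x+1,t)=y(x,t)+1$, while $y(x,t+1)-y(x,t)$ is constant.

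Let $\Xi_0$ be a smooth real function on $\Tt^N$ with $\|\Xi_0\|=1$. Suppose it
vanishes near the diagonals and is invariant under a common translation of all
its variables. Set
$$
\Xi=\Xi_0\big(y(x_1,t),\dots,y(x_N,t)\big)\prod_k\sqrt{y_x(x_k,t)}.
$$
Then $\Xi$ is periodic in $t$, $\|\Xi\|=1$, and
\begin{equation}\label{cont}
\partial_t\Xi^2+\sum_k\partial_k\big(v(x_k,t)\,\Xi^2\big)=0 .
\end{equation}
On the support of $\Xi$, the function $U=\log|\Phi|$ satisfies
$$
\ep U_t+\Gamma_N=\sum_k\Big(\frac{\ep^2}2\partial_k^2U
+\frac12(\ep\partial_kU-c)^2+V(x_k,t)\Big).
$$
Multiply by $\Xi^2$, integrate over $\Tt^{N+1}$, and use (\ref{cont}). With
$$
a_k=(\ep\partial_kU-c)\,\Xi,\qquad b_k=v(x_k,t)\,\Xi-\ep\partial_k\Xi,
$$
the result is
$$
\Gamma_N=\sum_k\int_{\Tt^{N+1}}
\Big((a_k+c\,\Xi)b_k+\frac{a_k^2}2+V(x_k,t)\,\Xi^2\Big).
$$
Now $a_kb_k+a_k^2/2\ge-b_k^2/2$. After one more integration by parts,
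\begin{equation}\label{DV}
\Gamma_N\ge\sum_k\int_{\Tt^{N+1}}\Big[\Big(cv-\frac{v^2}2-\frac\ep2v_x+V\Big)
(x_k,t)\,\Xi^2-\frac{\ep^2}2(\partial_k\Xi)^2\Big].
\end{equation}

Consider $\Delta=|\det(e^{2\pi imy_k})|/\sqrt{N!}$, where $|m|\le(N-1)/2$ and
$1\leq k\leq N$. It is Lipschitz, translation invariant, and zero on the
diagonals. It is the $H^1$ limit of functions $\Xi_0$ as above, namely
normalized smooth functions of $\Delta$ that vanish where $\Delta$ is small. So
(\ref{DV}) holds for $\Xi_0=\Delta$.

In that case $\Xi$ is the modulus of the normalized Slater determinant of the
orthonormal functions $\chi_m=\sqrt{y_x}\,e^{2\pi imy}$. Its one particle
density is $\sum|\chi_m|^2=Ny_x$. Moreover
\begin{align*}
\sum_k\int_{\Tt^{N+1}}(\partial_k\Xi)^2&\le\sum_m\int|\partial_x\chi_m|^2\\
&=N\int(\partial_x\sqrt{y_x})^2+\frac{\pi^2N(N^2-1)}3\int y_x^3 .
\end{align*}
Substituting in (\ref{DV}),
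$$
\pi\ep\Gamma_N\ge\frac{\pi\ep N}\eta\int\Big(cq-\frac{q^2}{2\theta}+V\theta\Big)
-\frac{(\pi\ep N)^3}{6\eta^3}\int\theta^3-O(\ep).
$$
Thus $\liminf\pi\ep\Gamma_N\ge J(\theta,q)$, and proposition \ref{props}(a)
finishes the proof. \cqd

\section{The vanishing viscosity limit}\label{sec6}

We now pass from sums of exponents to $\Hh_\ep$ itself, and then to the
measures. The differentiability of $G$, which (\ref{defH}) presupposes, is
obtained along the way.

\begin{teo}\label{main}
On $\eta>0$ the function $G$ is superharmonic and locally $C^{1,1}$. The
function $\Hh$ defined by (\ref{defH}) is continuous on $\Cc$, and
$\Hh_\ep\to\Hh$ locally uniformly on $\Cc$ as $\ep\to0$.
\end{teo}
\Pf Fix $c$, and let $\lambda_j=\ep\log|\Lambda_j(c)|$ and
$\lambda_0=\lambda_1$. One of the two ends of the interval
$I_j=(\pi(j-1)\ep,\pi j\ep)$ lies in $2\pi\ep\Zz$. By theorem
\ref{complexcell} and the continuity of $|\Lambda_j|$, the limit of
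$h_\ep(c,\cdot)$ at that end is $\lambda_j$. Since $h_\ep$ is decreasing,
\begin{equation}\label{sandwich}
\lambda_{j+1}\le h_\ep(c,\eta)\le\lambda_{j-1}\qquad\text{for }\eta\in I_j .
\end{equation}
The $\lambda_j$ are bounded above, by (\ref{real}). For odd $N'>N\ge j$ we have
$\lambda_j\ge(\Gamma_{N'}-\Gamma_N)/(N'-N)$. So theorem \ref{sums} bounds them
below as long as $\ep j$ is bounded. Summing (\ref{sandwich}) and using theorem
\ref{sums} again, we get $G_\ep(c,\eta)\to G(c,\eta)$ for every $\eta>0$.

These functions are convex in $c$ and concave in $\eta$, so the convergence is
locally uniform \cite[Theorem 35.4]{Rock}. By (\ref{gaps}), $\Delta G\le0$. By
proposition \ref{props}(c), the Hessian of $G$ is locally bounded below. These
two facts bound the Hessian, so $G$ is locally $C^{1,1}$. The partial
derivatives $h_\ep$ and $k_\ep$ lie between backward and forward difference
quotients of $G_\ep$. Hence they converge to $G_\eta$ and $G_c$, locally
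uniformly on $\eta>0$.

It remains to treat the real axis. Concavity and $G(c,0^+)=0$ give
$$
\frac{G(c,2\eta)-G(c,\eta)}\eta\le G_\eta(c,\eta)\le\frac{G(c,\eta)}\eta .
$$
By proposition \ref{props}(d), $G_\eta\to\alpha$ locally uniformly as
$\eta\to0$. For $0\le\eta\le\eta_0$ we have
$$
h_\ep(c,\eta_0)\le h_\ep(c,\eta)\le\Hh_\ep(c).
$$
By (\ref{real}), both bounds are close to $\alpha(c)$ if $\eta_0$, and then
$\ep$, are small. In particular $G_\ep=O(\eta)$, locally uniformly in $c$.
Convexity in $c$ then gives $k_\ep=O(\eta)$, and likewise $G_c=O(\eta)$. The
lower half plane follows by conjugation. \cqd

\begin{cor}[Weyl law]\label{weyl}
Let $c\in\Rr$. If $\pi\ep j\to\eta\ge0$, then
$$
\ep\log|\Lambda_j(c)|\to\Re\Hh(c+i\eta).
$$
For each $E<\alpha(c)$ there is a unique $\eta>0$ with $\Re\Hh(c+i\eta)=E$, and
$$
\#\{j:|\Lambda_j(c)|\ge e^{E/\ep}\}\sim\frac\eta{\pi\ep}.
$$
\end{cor}
\Pf We saw that $\lambda_j$ is the limit of $h_\ep$ at an end of $I_j$. By
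proposition \ref{props} and theorem \ref{main}, $G_\eta$ decreases strictly and
continuously from $\alpha(c)$ to $-\infty$. \cqd

The imaginary part has a dynamical meaning. The nodal lines of $\Re\psi$ are
level curves of $\eta x+\Im u-k_\ep t$, so their mean speed is $k_\ep/\eta$. By
theorem \ref{main} this tends to $\int q/\eta$, the mean speed of the maximizer.
By proposition \ref{props}(d) and convexity, that speed tends, as $\eta\to0$,
to the rotation number $\alpha'(c)$ wherever the latter exists.

For odd $N$, let $\Phi^*$ be the periodic solution of the adjoint of
(\ref{Phi}), normalized so that $\Phi\Phi^*$ is a probability density on $\Tt^N$
at each time. Let $n_\ep(x,t)$ be its one particle density, which has mass $N$.
For $N=1$ this is the density of the stochastic Mather measure.

\begin{teo}\label{measures}
If $\pi\ep N\to\eta>0$, then $\pi\ep\,n_\ep\to\theta$ weakly as measures on
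$\Tt^2$, where $(\theta,q)$ is the maximizer of (\ref{primal}).
\end{teo}
\Pf Let $W$ be smooth, and let $\Gamma_N(s)$ correspond to the potential
$V+sW$. By the Feynman-Kac formula on $C$ and H\"older's inequality,
$\Gamma_N(s)$ is convex. First order perturbation of the simple eigenvalue
gives $\Gamma_N'(0)=\int Wn_\ep$. Thus $s\int Wn_\ep\le\Gamma_N(s)-\Gamma_N(0)$.
Theorem \ref{sums} and proposition \ref{props}(e) yield
$$
\limsup_{\ep\to0}\ s\int W\,\pi\ep\,n_\ep\le s\int W\theta+C|s|^{3/2}.
$$
Divide by $|s|$ and let $s\to0$ from each side. \cqd

\section{A trace formula}\label{sec7}

Although each $\Hh_\ep$ is holomorphic off a family of lines, the limit usually
is not. In this section we measure the defect. Let $\nu=-\Delta G\ge0$. Then
$\partial\Hh/\partial\bar P=-i\nu/2$ on the upper half plane. By (\ref{gaps}),
$\nu$ is the limit of the distribution of the spectral gaps $\gamma_j$.

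\begin{teo}\label{trace}
Let $\tilde V(x,t)=V(x,t)-\int_0^1V(x',t)\,dx'$. Then for every real $c$
$$
\alpha(c)=\frac{c^2}2+\langle V\rangle
+\frac1\pi\int_{\Im z>0}\frac{\Im z}{|z-c|^2}\,d\nu(z),
$$
and
$$
\int_{\Im z>0}\Im z\,d\nu(z)=\frac\pi2\int\tilde V^2 .
$$
In particular, $\Hh$ is holomorphic on the upper half plane if and only if $V$
does not depend on $x$.
\end{teo}
\Pf Put $g=G-G_0\geq0$. In (\ref{dualeq}) take $\phi=\phi(t)$ with
$\phi'=\langle V\rangle-\int_0^1V\,dx$, and
$\lambda=c^2/2+\langle V\rangle-\eta^2/2$. Then
$A_\phi-\lambda=\eta^2/2+\tilde V$. Expanding $F$ gives, uniformly in $c$,
$$
g\le\frac1{2\eta}\int\tilde V^2+O(\eta^{-3})\qquad(\eta\to\infty).
$$
For the opposite bound let $c=0$, and let $W$ be smooth with zero mean in $x$.
For large $\eta$, the pair $\theta=\eta+W/\eta$,
$q=-\eta^{-1}\partial_x^{-1}W_t$ is admissible. It gives
$$
g(0,\eta)\ge\frac1\eta\int\Big(\tilde VW-\frac{W^2}2\Big)-O(\eta^{-3}).
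$$
Letting $W$ approach $\tilde V$, we conclude that
$\eta\,g(0,\eta)\to\frac12\int\tilde V^2$.

The function $g$ is nonnegative and superharmonic. By the above and proposition
\ref{props}(b), $g\le C\min(\eta,1/\eta)$. So its greatest harmonic minorant is
zero, and the Riesz decomposition reads
$$
g(P)=\int\mathcal G(P,z)\,d\nu(z),\qquad
\mathcal G(P,z)=\frac1{2\pi}\log\Big|\frac{P-\bar z}{P-z}\Big| .
$$
With $b=\Im z$ we have
$\mathcal G(i\eta,z)\le\frac1{2\pi}\log\frac{\eta+b}{|\eta-b|}$. Therefore
$\int_R^{2R}\mathcal G(i\eta,z)\,d\eta\le Cb$ for all $R$, and this integral
tends to $b\log2/\pi$ as $R\to\infty$. Integrate $g(i\eta)$ over $[R,2R]$.
Fatou's lemma shows that $\int\Im z\,d\nu$ is finite. Dominated convergence
then gives
\begin{equation}\label{abel}
\lim_{\eta\to\infty}\eta\,g(i\eta)=\frac1\pi\int\Im z\,d\nu,
\end{equation}
which is the second formula.

The map $z\mapsto-1/(z-c)$ preserves $\mathcal G$. It sends $c+i/\eta$ to
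$i\eta$, and replaces $\Im z$ by $\Im z/|z-c|^2$. By proposition
\ref{props}(d), $\eta\,g(c+i/\eta)\to\alpha(c)-c^2/2-\langle V\rangle$. So the
argument for (\ref{abel}) also gives the first formula. \cqd

\section{Explicit formulas and examples}\label{sec8}

We first show that $\Hh$ agrees with the complex Bohr-Sommerfeld rule whenever
that rule makes sense. Then we discuss two classes of examples.

\begin{pro}\label{verif}
Let $P=c+i\eta$ with $\eta>0$.
\begin{enumerate}
\item[(a)] Let $\phi\in C^1(\Tt^2)$ and $\lambda\in\Rr$. Suppose that
$\theta=(2(A_\phi-\lambda)_+)^{1/2}$ and $q=(c+\phi_x)\theta$ form an admissible
pair of mass $\eta$. Then this pair is the maximizer, and
$\Hh(P)=\lambda+i\int q$.
\item[(b)] Suppose a complex $u\in C^1(\Tt^2)$ satisfies
$$
u_t+\frac12(P+u_x)^2+V=E,\qquad\Im(P+u_x)\ge0 .
$$
Then $\Hh(P)=E$ and $\theta=\Im(P+u_x)$.
\item[(c)] Suppose $\|V\|_A=\sum|\hat V(\xi,\tau)|$ is finite. Then such a $u$
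exists whenever $\eta^2>2\|V\|_A$, and $\Hh$ is holomorphic in that region.
\end{enumerate}
\end{pro}
\Pf (a) Admissibility gives
$$
J(\theta,q)=\int\Big(A_\phi\theta-\frac{\theta^3}6\Big)
=\lambda\eta+\int F(A_\phi-\lambda).
$$
So the pair is optimal by (\ref{dualeq}). The same $\phi$ and $\lambda$ give
$G(c,\eta')\le G(c,\eta)+\lambda(\eta'-\eta)$ for all $\eta'$, whence
$G_\eta=\lambda$.

(b) Take $\phi=\Re u$, $\lambda=\Re E$, $\theta=\Im(P+u_x)$ and
$q=(c+\phi_x)\theta$. The real part of the equation is
$A_\phi-\lambda=\theta^2/2$. The imaginary part is $\Im u_t+q=\Im E$, which
gives $\theta_t+q_x=0$ and $\int q=\Im E$. Now apply (a).

(c) Let $T$ be the Fourier multiplier $\xi/(\tau+P\xi)$, taken to be $0$ for
$\xi=0$. Its norm on the Wiener algebra is at most $1/\eta$. The map
$r\mapsto-T(V+r^2/2)$ is a contraction of the ball of radius
$\eta-(\eta^2-2\|V\|_A)^{1/2}<\eta$. Its fixed point $r$ is holomorphic in $P$.
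Put $E=P^2/2+\int(V+r^2/2)$, and solve $u_t+Pu_x=E-P^2/2-V-r^2/2$ by Fourier
series. Then $u\in C^1$ and $u_x=r$, so (b) applies. \cqd

Suppose that $V=V(x)$. For $\Im E>0$, part (b) gives
$$
\Hh(P)=E\qquad\text{at}\qquad P=\int_0^1\sqrt{2(E-V)}\,dx .
$$
For $\min V<E<\max V$, apply (a) with $\lambda=E$ and
$c+\phi_x=s\sqrt{2(E-V)_+}$, where $|s|\le1$. We find that $\Hh(c+i\eta)=E$
whenever
$$
\eta=\int_0^1\sqrt{2(V-E)_+}\,dx,\qquad|c|\le\int_0^1\sqrt{2(E-V)_+}\,dx .
$$
These segments fill a region above the flat piece of $\alpha$. There the
maximizer has a vacuum, and $\Hh$ is real and not holomorphic. For $c=0$,
corollary \ref{weyl} reduces to Weyl's law for Hill's operator.

Finally, our results cover Hamiltonians $\frac12p^2+b(x,t)p+V$ with $b$ smooth
and periodic. In particular they cover the operators
$\partial_t-\frac\ep2\partial_x^2+b\,\partial_x$ of small random perturbations
of arbitrary periodically forced flows on the circle. Indeed, write
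$b=b_0+\beta'(t)+B_x$, with $b_0$ constant and $\beta$, $B$ periodic. If $u$
solves the cell problem for this Hamiltonian, then
$(u+B)(x+\beta(t),t)+P\beta(t)$ solves (\ref{cell}) with momentum $P+b_0$ and
potential
$$
\Big(V-B_t-\beta'B_x-\frac12(b_0+B_x)^2+\frac\ep2B_{xx}\Big)(x+\beta(t),t).
$$
This potential converges uniformly as $\ep\to0$. By the maximum principle,
$\Gamma_N$ is $N$-Lipschitz in the potential for the uniform norm. So theorem
\ref{sums}, and with it section \ref{sec6}, applies to uniformly convergent
families of potentials.

\end{document}
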